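\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem*{pdconj}{Potential Density Conjecture}

\def\ra{\rightarrow}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\Br{\mathrm{Br}}
\def\Gal{\mathrm{Gal}}
\def\Sp{\mathrm{Sp}}
\def\Nm{\mathrm{N}}
\def\inv{\mathrm{inv}}

\title[Potential density for conic bundles]{Potential density for conic bundles over rational surfaces}
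\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjectures of Batyrev and Manin presuppose that the rational points of a rationally connected variety become Zariski dense over some number field. Conic bundles over $\bP^2$ with discriminant of large degree are a standard test case. We prove that for every $d\ge 6$, and for every plane curve of degree $d$ over a given number field outside a thin set, all conic bundles with that discriminant have potentially dense rational points. They potentially have the Hilbert property, and the number of soluble fibers of height at most $B$ is within a factor $\sqrt{\log B}$ of Serre's upper bound. The proof combines a sieve with the Galois action on the $2$-torsion of the Jacobian of the discriminant. We extend the result to Severi--Brauer fibrations over rational surfaces and deduce lower bounds in Manin's conjecture.
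\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Fix a number field $F$, a smooth projective rationally connected $F$-variety $X$, and a height $H_L$ attached to an ample divisor $L$. For $A\subset X(F)$ put
$$
N(A,L,B)=\#\{y\in A \mid H_L(y)\le B\}.
$$
The conjectures of Batyrev and Manin \cite{BM}, in their present form \cite{LST}, predict that if $F$ is large enough and a suitable thin set $Z$ is removed, then
\begin{equation}
\label{eqn:manin}
N(X(F)\setminus Z,L,B)\asymp B^{a(X,L)}(\log B)^{b(X,L)-1}.
\end{equation}
Here $a(X,L)$ is the least $t$ for which $K_X+tL$ is pseudo-effective, and $b(X,L)$ is the codimension of the smallest supported face of the pseudo-effective cone containing $K_X+a(X,L)L$. Lehmann, Tanimoto and Tschinkel \cite{LTT} studied how these invariants behave on subvarieties, and the geometry behind \eqref{eqn:manin} is now well understood \cite{LST}. On the arithmetic side, they point out \cite[Section 8]{LTT} that the weakest form of a lower bound is already open:

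\begin{pdconj}
Every rationally connected variety over $\Qbar$ has a model over a number field $F$ whose $F$-points are Zariski dense.
\end{pdconj}

This is clear for unirational varieties, and hence in dimension at most two. Elliptic fibrations settle it for most smooth Fano threefolds \cite{HT}, \cite{BT}; see \cite{Has} for a survey and \cite{ChT} for recent work on sextic double solids.

Among threefolds, conic bundles over $\bP^2$ form an unbounded class on which these geometric methods have had little success. Let $\pi:X\ra\bP^2$ be a standard conic bundle whose discriminant $\Delta$ is smooth of degree $d$. Then $X$ is irrational for $d\ge6$ \cite{Bea77}, and its conic bundle structure is birationally unique for $d\ge12$ \cite{Sar}. Unirationality results are available for $d\le 8$ \cite{Mel}. For large $d$ these threefolds are the usual candidates for rationally connected varieties that are not unirational; see \cite{Pro}.

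Arithmetically, the problem is to find points $x\in\bP^2(F)$ for which the conic $\pi^{-1}(x)$ is soluble. Schinzel's hypothesis supplies such points, by an argument going back to \cite{CTSan}; see \cite{CTSD} and \cite[Chapter 3]{Wit}. Unconditional methods apply when the discriminant is a union of linear pieces \cite{BMS}, \cite{LRS}, when it has small degree \cite{FLS}, or on average over conic bundles with one-dimensional base \cite{SS}, \cite{BST}. As far as we know, potential density has not been established for a Zariski dense set of conic bundles in any degree $d\ge 9$.

We establish it in every degree. Throughout, $H$ is the standard anticanonical height on $\bP^2(F)$, so that there are $\asymp B$ points with $H(x)\le B$. A variety $X$ over $\Qbar$ \emph{potentially has the Hilbert property} if it has a model over a number field $F$ such that $X(F)$ is not thin. This implies potential density. A number field is \emph{sufficiently large} if it contains a certain fixed number field, over which a model of $\pi$ has been chosen.

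\begin{theo}
\label{thm:main}
Let $F_0$ be a number field and let $d\ge 6$. The following holds for all plane curves $\Delta$ of degree $d$ over $F_0$ outside a thin subset of $|\cO_{\bP^2}(d)|(F_0)$. Let $\pi:X\ra\bP^2$ be any standard conic bundle over $\Qbar$ with discriminant $\Delta$. Then, for every sufficiently large finite Galois extension $F/F_0$,
\begin{equation}
\label{eqn:count}
\#\{x\in\pi(X(F)) \mid H(x)\le B\}\gg \frac{B}{\log B},\qquad B\ra\infty,
\end{equation}
and $X(F)$ is not thin. In particular, rational points are potentially dense on $X$.
\end{theo}

The theorem applies to $100\%$ of the plane curves of degree $d$ over $\bQ$, ordered by height. Birational classes over $\bP^2$ of standard conic bundles with discriminant $\Delta$ correspond to the nonzero elements $\eta\in H^1(\Delta_\Qbar,\bZ/2)$. The pairs $(\Delta,\eta)$ covered by the theorem are therefore Zariski dense in every component of their parameter space. The left side of \eqref{eqn:count} is $O(B/\sqrt{\log B})$ by \cite{Ser90} and \cite{LS}, so the power of $B$ is the correct one.

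With no hypothesis on the curve, we still obtain many of the conic bundles.

\begin{theo}
\label{thm:every}
Let $\Delta$ be any smooth plane curve of degree $d\ge5$ over $\Qbar$. There is a subspace $W\subset H^1(\Delta,\bZ/2)$ of dimension at least $d^2-5d+2$ such that the conic bundles corresponding to the nonzero elements of $W$ potentially have the Hilbert property.
\end{theo}

The plane may be replaced by any rational surface, and conics by Severi--Brauer varieties (see Definition~\ref{defi:SB}).

\begin{theo}
\label{thm:surfaces}
Let $S$ be a smooth projective surface that is rational over a number field $F_0$, and let $A$ be an ample divisor on $S$. There is an $m_0$ with the following property. For all $m\ge m_0$, all primes $\ell$, and all $\Delta\in|mA|(F_0)$ outside a thin set depending on $m$ and $\ell$, every Severi--Brauer fibration of exponent $\ell$ over $S_\Qbar$ with discriminant $\Delta$ potentially has the Hilbert property.
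\end{theo}

We draw two consequences for \eqref{eqn:manin}.

\begin{theo}
\label{thm:manin}
Let $X$ and $F$ be as in Theorem~\ref{thm:main}, and let $Z\subset X(F)$ be any thin set.
\begin{enumerate}
\item If $d\ge12$, then the lower bound in \eqref{eqn:manin} holds for every ample divisor $L$ on $X$.
\item If $d=6$ and $X\subset\bP^2\times\bP^2$ is a divisor of bidegree $(2,2)$, then
$$
N(X(F)\setminus Z,-K_X,B)/B\ra\infty .
$$
\end{enumerate}
\end{theo}

The threefolds in (2) are primitive Fano threefolds of degree $12$, and $-K_X$ is balanced by \cite[Section 7]{LTT}. Thus no curve or surface outside the exceptional set is expected to contribute more than $O(B)$ points, which is the order of Manin's lower bound \cite{Man}. The predicted order for $X$ is $B\log B$.

The idea of the proofs is to consider all conic bundles with discriminant $\Delta$ at once. Together with zero, their Brauer classes form an $\bF_2$-vector space $V$ of dimension $(d-1)(d-2)$. A sieve produces many points $x$ that meet $\Delta$ modulo at most $2d$ primes. Each such prime imposes one linear condition on $V$. Since the dimension is quadratic in $d$, the fiber over $x$ is soluble for a large subspace of $V$. We have no control over this subspace. However, for most $\Delta$ it contains a Galois conjugate $\sigma\eta$ of the class we want, and then $\sigma^{-1}x$ is a soluble point for $\eta$. The local computation is the one used under Schinzel's hypothesis in \cite{CTSan} and \cite{CTSD}. The new step is the use of Galois conjugation, which lets almost primes do the work of primes.

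This also shows where the method stops. It needs $\eta$ to have many conjugates over the field of definition of $\Delta$, so it does not prove potential density for every conic bundle. Nor does it reach the expected power of $\log B$ in \eqref{eqn:count} or in Theorem~\ref{thm:manin}(2).

The paper is arranged as follows. Section~\ref{sect:prelim} collects the results that we quote. Section~\ref{sect:sieve} constructs points that meet the discriminant at few primes, and Section~\ref{sect:galois} derives a general criterion for the vanishing of Brauer classes. In Section~\ref{sect:conic} we check this criterion and prove Theorems~\ref{thm:main}--\ref{thm:surfaces}. Section~\ref{sect:applications} contains the proof of Theorem~\ref{thm:manin}.

\section{Preliminaries}
\label{sect:prelim}

Number fields are subfields of $\Qbar\subset\bC$. Varieties are geometrically integral, and cohomology is \'etale cohomology. A prime ideal $\fp$ of a number field has residue field $\bF_\fp$ and norm $\Nm\fp$.

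\subsection{Thin sets}

Let $X$ be a variety over a number field $F$. A subset of $X(F)$ is \emph{thin} if it lies in the union of a proper closed subset and finitely many sets $g(Y(F))$, where $g:Y\ra X$ is a dominant generically finite morphism of degree at least two from an integral scheme. We use three standard facts.

\begin{itemize}
\item[(T1)] A thin subset of $\bP^n(F)$ contains $O(T^{n+1/2}\log T)$ of the $\asymp T^{n+1}$ points whose standard height relative to $F$ is at most $T$ \cite[\S13.1]{SerMW}. In particular, a thin subset of $\bP^2(F)$ has $O(B^{5/6}\log B)$ points with $H(x)\le B$.
\item[(T2)] If $F'/F$ is finite, a subset of $X(F)$ that is thin in $X(F')$ is thin in $X(F)$ \cite[Proposition 3.2.1]{SerGal}.
\item[(T3)] For a Galois \'etale cover of $X$ with group $G$, the decomposition group at $x\in X(F)$ is all of $G$ for $x$ outside a thin set \cite[Proposition 3.3.1]{SerGal}.
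\end{itemize}

The next lemma is the usual fibration argument for the Hilbert property; compare \cite{BFP}.

\begin{lemm}
\label{lemm:fibration}
Let $\pi:X\ra U$ be a smooth surjective morphism of $F$-varieties with geometrically integral fibers, and let $Z\subset X(F)$ be thin. Then $Z\cap X_x(F)$ is thin in the fiber $X_x$ for all $x\in U(F)$ outside a thin set.
\end{lemm}

\begin{proof}
A proper closed subset of $X$ does not contain a general fiber. So we may assume that $Z=g(Y(F))$ with $g$ as above, and we may shrink $Y$ freely. Let $K$ be the algebraic closure of $F(U)$ in $F(Y)$. If $K\ne F(U)$, then after shrinking $Y$ the map $\pi\circ g$ factors through a generically finite cover of $U$ of degree at least two, so $\pi(Z)$ is thin. If $K=F(U)$, the generic fiber of $Y\ra U$ is geometrically integral. For $x$ in a dense open subset of $U$, the fiber $Y_x$ is then geometrically integral and $Y_x\ra X_x$ is dominant and generically finite of degree $\deg g$.
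\end{proof}

\subsection{Brauer groups and conic bundles}

Let $S$ be a smooth projective geometrically rational surface over $F_0$, and let $\Delta\subset S$ be a smooth geometrically irreducible curve of genus $g$. For each prime $\ell$, the residue map is an isomorphism of $\Gal(\Qbar/F_0)$-modules
\begin{equation}
\label{eqn:residue}
\partial:\Br\big((S\setminus\Delta)_\Qbar\big)[\ell]\stackrel{\sim}{\longrightarrow} H^1(\Delta_\Qbar,\bZ/\ell),
\end{equation}
by \cite[Theorem 1]{AM}. These are $\bF_\ell$-vector spaces of dimension $2g$.

\begin{defi}
\label{defi:SB}
A \emph{Severi--Brauer fibration of exponent $\ell$ with discriminant $\Delta$} is a projective morphism $\pi:X\ra S_\Qbar$ of varieties whose generic fiber is a Severi--Brauer variety with Brauer class a nonzero element of the group \eqref{eqn:residue}.
\end{defi}

A \emph{standard conic bundle} is a flat morphism from a smooth projective threefold to $S_\Qbar$, of relative Picard rank one, whose fibers are plane conics. If its singular fibers lie exactly over the smooth curve $\Delta$, then they are pairs of distinct lines. These lines form a connected \'etale double cover of $\Delta_\Qbar$, which is the residue of the Brauer class of the generic fiber. So we obtain a fibration as in Definition~\ref{defi:SB} with $\ell=2$. Every nonzero class arises in this way \cite{AM}, \cite{Sar}, \cite{Pro}.

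We also use the following facts, all of which can be found in \cite{CTS}. Let $U$ be a smooth variety over a number field $F$.
\begin{itemize}
\item[(B1)] The group $\Br(U_\Qbar)$ is the direct limit of the groups $\Br(U_{F'})$ over finite extensions $F'/F$. Every class in $\Br(U)$ extends to a model of $U$ after finitely many primes are inverted. The Brauer group of a regular integral scheme injects into that of its function field.
\item[(B2)] For $\alpha\in\Br(U)$ and a place $v$, the function $x\mapsto\inv_v\alpha(x)\in\bQ/\bZ$ is locally constant on $U(F_v)$. For finite $v$ we have $\Br(\cO_v)=0$. A class in $\Br(F)$ is zero if all its local invariants are zero.
\item[(B3)] Let $\fp\nmid\ell$, let $\mathcal D\subset\bP^2_{\cO_\fp}$ be a curve that is smooth over $\cO_\fp$, and let $\alpha\in\Br(\bP^2_{\cO_\fp}\setminus\mathcal D)[\ell]$ have residue $\partial\alpha\in H^1(\mathcal D,\bZ/\ell)$. Suppose that $x\in\bP^2(\cO_\fp)$ meets $\mathcal D$ at its reduction $\bar x$ with finite multiplicity $m$. Then the residue of $\alpha(x)$ is $m\cdot\partial\alpha(\bar x)\in H^1(\bF_\fp,\bZ/\ell)\cong\bZ/\ell$ \cite[\S3.7]{CTS}. In particular, $\partial\alpha(\bar x)=0$ implies $\inv_\fp\alpha(x)=0$.
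\end{itemize}

\subsection{Monodromy}

The cup product is a symplectic form on $H^1(\Delta_\Qbar,\bZ/\ell)$. For $\ell=2$, a \emph{quadratic refinement} is a quadratic form $q$ whose polar form is the cup product. We write $\mathrm O(q)$ for its orthogonal group.

\begin{prop}
\label{prop:monodromy}
Let $\Gamma$ be the geometric monodromy group acting on $H^1(\Delta_\Qbar,\bZ/\ell)$ as $\Delta$ varies over the smooth members of a linear system.
\begin{enumerate}
\item For plane curves of degree $d\ge5$ we have $\Gamma=\Sp_{2g}(\bF_\ell)$, unless $\ell=2$ and $d$ is odd. In that case $\Gamma=\mathrm O(q)$ for a quadratic refinement $q$.
\item Let $A$ be an ample divisor on a rational surface $S$, and let $m$ be large in terms of $S$ and $A$. For $|mA|$, either $\Gamma=\Sp_{2g}(\bF_\ell)$, or $\ell=2$ and $\Gamma=\mathrm O(q)$ for a quadratic refinement $q$.
\end{enumerate}
In both cases, all members $\Delta$ defined over $F_0$ outside a thin set are smooth, and the image of $\Gal(\Qbar/F_0)$ in the automorphism group of $H^1(\Delta_\Qbar,\bZ/\ell)$ contains $\Gamma$.
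\end{prop}

\begin{proof}
By \cite[Th\'eor\`eme 4]{Bea86}, the integral monodromy group for plane curves is $\Sp_{2g}(\bZ)$ if $d$ is even, and the stabilizer in $\Sp_{2g}(\bZ)$ of a quadratic refinement if $d$ is odd.

The argument of \cite{Bea86} also applies in case (2). Since $S(\bC)$ is simply connected, Lefschetz theory shows that for $mA$ very ample the vanishing cycles generate $H_1(\Delta(\bC),\bZ)$ and are conjugate up to sign. For large $m$, the system $|mA|$ contains a curve whose only singularity is of type $E_6$, and it induces a versal deformation of this singularity. Hence six of the vanishing cycles have intersection diagram $E_6$. By Janssen's theorem \cite{Jan}, in the form \cite[Th\'eor\`eme 3]{Bea86}, these conditions imply that the integral monodromy group is $\Sp_{2g}(\bZ)$ or the stabilizer of a quadratic refinement.

The descriptions of $\Gamma$ follow because $\Sp_{2g}(\bZ)\ra\Sp_{2g}(\bZ/2\ell)$ is surjective. The last assertion follows from (T3), applied to the cover trivializing the local system with fibers $H^1(\Delta_\Qbar,\bZ/\ell)$.
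\end{proof}

\subsection{The lower bound sieve}

We need the following consequence of the sieve of Rosser and Iwaniec.

\begin{theo}[{\cite[Theorem 11.13]{FI}}]
\label{theo:sieve}
For every integer $\kappa\ge1$ there is a number $\beta_\kappa$, with $\beta_1=2$, that has the following property. Let $\rho$ be a multiplicative function on squarefree integers such that $0\le\rho(p)<1$ and
\begin{equation}
\label{eqn:dimension}
\prod_{w\le p<z}(1-\rho(p))^{-1}\le\Big(\frac{\log z}{\log w}\Big)^{\kappa}\Big(1+\frac{C}{\log w}\Big),\qquad 2\le w<z .
\end{equation}
Let $(a_y)$ be a finite family of positive integers, let $M>0$, and write
$$
\#\{y : r\mid a_y\}=\rho(r)M+R_r
$$
for squarefree $r$. Fix $s>\beta_\kappa$. If $D$ is large in terms of $\kappa,C,s$, then the number of $y$ such that $a_y$ has no prime factor less than $D^{1/s}$ is at least
$$
\frac{cM}{(\log D)^{\kappa}}-\sum_{r<D}\mu^2(r)|R_r|,
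$$
where $c>0$ depends only on $\kappa,C,s$.
\end{theo}

\section{Points that meet the discriminant at few primes}
\label{sect:sieve}

Let $F$ be a number field of degree $n$. Let $f\in\cO_F[x_0,x_1,x_2]$ be a form of degree $e\ge1$ with at most $\kappa$ distinct irreducible factors over $\Qbar$, and let $U\subset\bP^2$ be the complement of $\{f=0\}$. We say that $x\in U(F)$ \emph{meets $f$ at $\fp$} if $f$ vanishes at the reduction of $x$ in $\bP^2(\bF_\fp)$.

The next statement is a routine application of the sieve. What matters to us is that the bound $\beta_\kappa e$ is linear in $e$ and does not depend on $F$.

\begin{prop}
\label{prop:sieve}
Let $\Sigma$ be a finite set of places of $F$ that contains the archimedean places and all $\fp$ such that $f$ vanishes at every point of $\bF_\fp^3$. For $v\in\Sigma$ let $\Omega_v\subset U(F_v)$ be a nonempty open set. Let $P$ be the set of $x\in U(F)$ such that
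\begin{enumerate}
\item $x\in\Omega_v$ for all $v\in\Sigma$, and
\item $x$ meets $f$ at no more than $\beta_\kappa e$ primes outside $\Sigma$.
\end{enumerate}
Then $\#\{x\in P\mid H(x)\le B\}\gg B/(\log B)^{\kappa}$ as $B\ra\infty$.
\end{prop}

\begin{proof}
Choose $\epsilon>0$ so small that $s=\beta_\kappa+\epsilon$ satisfies
\begin{equation}
\label{eqn:eps}
0<\frac{es}{1-2\epsilon}<\lfloor\beta_\kappa e\rfloor+1 .
\end{equation}
Implied constants may depend on $F$, $f$, $\Sigma$, the $\Omega_v$ and $\epsilon$.

For each finite $v\in\Sigma$, fix a residue class in $\cO_v^3$ modulo a power of $v$ that consists of primitive vectors lying over $\Omega_v$. Fix also a compact box $\mathfrak B\subset(F\otimes\bR)^3$ with nonempty interior, whose points are nonzero and lie over $\Omega_v$ at every archimedean place $v$. For large $Y$, let $\mathcal Y$ be the set of $y\in\cO_F^3\cap Y^{1/n}\mathfrak B$ in the chosen residue classes. Every $y\in\mathcal Y$ satisfies
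\begin{equation}
\label{eqn:size}
0<|\Nm_{F/\bQ}f(y)|\ll Y^e .
\end{equation}

\emph{Distribution in residue classes.}
Let $\fq$ be a squarefree ideal prime to $\Sigma$ with $\Nm\fq\le Y$. By the finiteness of the class group and the unit theorem, the lattice $\fq\subset F\otimes\bR$ has a fundamental domain of diameter $O(\Nm\fq^{1/n})$. The same holds for its product with the fixed modulus at $\Sigma$. Hence every class in $(\cO_F/\fq)^3$ contains
$$
\frac{M}{\Nm\fq^3}\Big(1+O\big((\Nm\fq/Y)^{1/n}\big)\Big)
$$
elements of $\mathcal Y$, where $M$ is a fixed positive multiple of $Y^3$. Let $\rho(\fq)$ be the proportion of $(\cO_F/\fq)^3$ on which $f$ vanishes. This function is multiplicative, and
\begin{equation}
\label{eqn:level}
\#\{y\in\mathcal Y : \fq\mid f(y)\}=\rho(\fq)M\Big(1+O\big((\Nm\fq/Y)^{1/n}\big)\Big).
\end{equation}
For $\fp\notin\Sigma$ we have $\rho(\fp)<1$, and the Weil bound gives
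\begin{equation}
\label{eqn:weil}
\rho(\fp)\le\kappa\,\Nm\fp^{-1}+O(\Nm\fp^{-3/2}).
\end{equation}

\emph{Sifting.}
To apply Theorem~\ref{theo:sieve} as stated, we label prime ideals by prime numbers. List the primes outside $\Sigma$ as $\fp_1,\fp_2,\dots$ in order of nondecreasing norm, and let $p_j$ be the $j$-th prime number. The prime ideal theorem gives $\Nm\fp_j\asymp p_j$. Put
$$
a_y=\prod_{\fp_j\mid f(y)}p_j,\qquad \rho(p_j)=\rho(\fp_j).
$$
Condition \eqref{eqn:dimension} follows from \eqref{eqn:weil} and Mertens' formula
$$
\sum_{\Nm\fp\le t}\Nm\fp^{-1}=\log\log t+c_F+O(1/\log t).
$$
Let $D=Y^{1-2\epsilon}$. A squarefree integer $r=\prod_{j\in J}p_j$ divides $a_y$ exactly when $\fq=\prod_{j\in J}\fp_j$ divides $f(y)$. If $r<D$, then $\Nm\fq\le O(1)^{\#J}r\ll Y^{1-\epsilon}$. So \eqref{eqn:level} yields
$$
\sum_{r<D}\mu^2(r)|R_r|\ll Y^{3-\epsilon/n}\prod_{p<D}(1+\rho(p))\ll Y^{3-\epsilon/n}(\log Y)^\kappa .
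$$
Put $z=D^{1/s}$. By Theorem~\ref{theo:sieve} there are $\gg Y^3/(\log Y)^\kappa$ vectors $y\in\mathcal Y$ such that every $\fp\notin\Sigma$ dividing $f(y)$ has $\Nm\fp\gg z$. By \eqref{eqn:size}, the number of such primes is at most $es/(1-2\epsilon)+o(1)$. By \eqref{eqn:eps} it is at most $\beta_\kappa e$ when $Y$ is large.

\emph{Passing to the plane.}
Suppose that the three coordinates of one of these vectors $y$ are divisible by a prime $\fp$. Then $\fp\notin\Sigma$ and $\fp\mid f(y)$, so $\Nm\fp\gg z$. Since $0\notin\mathcal Y$, the number of $y\in\mathcal Y$ divisible by $\fp$ is $O(Y^3/\Nm\fp^3)$. After discarding $O(Y^3/z^2)$ vectors, we may therefore assume that the coordinates of $y$ generate the unit ideal.

Two such vectors with the same image in $\bP^2(F)$ differ by a unit that is bounded at every archimedean place, and there are $O(1)$ such units. Their images lie in $P$ and have $H(x)\ll Y^3$. It remains to take $Y^3$ to be a small constant times $B$.
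\end{proof}

\section{Galois conjugation and soluble fibers}
\label{sect:galois}

Let $F_0$ be a number field and let $f\in\cO_{F_0}[x_0,x_1,x_2]$ be a squarefree form of degree $e\ge1$ with at most $\kappa$ irreducible factors over $\Qbar$. Put $U=\bP^2\setminus\{f=0\}$ and
$$
k=\lfloor\beta_\kappa e\rfloor .
$$
Let $\ell$ be a prime, and let $V\subset\Br(U_\Qbar)[\ell]$ be a finite subgroup that is stable under $\Gal(\Qbar/F_0)$. Fix a point $o\in U(F_0)$.

\subsection{Equivariant lifts}

\begin{lemm}
\label{lemm:lift}
There are a finite Galois extension $F_1/F_0$ and a homomorphism
$$
V\ra\Br(U_{F_1})[\ell],\qquad \eta\mapsto\alpha_\eta,
$$
such that $\alpha_\eta$ maps to $\eta$ over $\Qbar$, $\alpha_\eta(o)=0$, and $\sigma(\alpha_\eta)=\alpha_{\sigma\eta}$ for all $\sigma\in\Gal(F_1/F_0)$. These properties persist over every finite Galois extension $F/F_0$ containing $F_1$.
\end{lemm}

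\begin{proof}
By (B1), a basis of $V$ lifts to $\ell$-torsion classes over some finite Galois extension $F'/F_0$. Extend these lifts linearly. The Galois action on $V$ then factors through $\Gal(F'/F_0)$. The finitely many classes $\alpha_\eta(o)$ and $\sigma(\alpha_\eta)-\alpha_{\sigma\eta}$, for $\eta\in V$ and $\sigma\in\Gal(F'/F_0)$, vanish over $\Qbar$. Hence they vanish over a finite Galois extension $F_1/F_0$ containing $F'$. Finally, if $F\supset F_1$ is Galois over $F_0$, then $\Gal(F/F_0)$ acts on classes pulled back from $U_{F'}$ through its quotient $\Gal(F'/F_0)$.
\end{proof}

Fix such a field $F$ and put $G=\Gal(F/F_0)$. Let $\Sigma$ be any finite $G$-stable set of places of $F$ that is large enough for the following to hold:
\begin{itemize}
\item $\Sigma$ contains the places required in Proposition~\ref{prop:sieve} and those above $\ell$;
\item every $\alpha_\eta$ extends to the complement $\cU$ of $\{f=0\}$ in the projective plane over the ring $\cO_\Sigma$ of $\Sigma$-integers;
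\item if the curve $\{f=0\}$ is smooth over $F$, then it is smooth over $\cO_\Sigma$.
\end{itemize}
By (B1) the extensions to $\cU$ are unique. They are therefore linear in $\eta$ and $G$-equivariant.

For $v\in\Sigma$, use (B2) to choose an open neighborhood $\Omega_v\subset U(F_v)$ of $o$ whose closure is compact and on which, closure included, all the $\alpha_\eta$ vanish. Since $o$ is defined over $F_0$, we can intersect these sets with their conjugates and assume that $\sigma(\Omega_v)=\Omega_{\sigma v}$ for $\sigma\in G$.

\subsection{Local conditions}

For $x\in U(F)$ and $\fp\notin\Sigma$ we define a subspace $V_{x,\fp}\subset V$. If $x$ does not meet $f$ at $\fp$, put $V_{x,\fp}=V$. Otherwise let $\bar x$ be the reduction of $x$, and put
$$
V_{x,\fp}=
\begin{cases}
\{\eta\mid \partial\alpha_\eta(\bar x)=0\} & \text{if the curve $\{f=0\}$ is smooth over $F$},\\
\{\eta\mid \inv_\fp\alpha_\eta(x)=0\} & \text{if it is singular.}
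\end{cases}
$$
In both cases $V_{x,\fp}$ is the kernel of a homomorphism to a group of order $\ell$, so it has codimension at most one. (The second formula would suffice for all the density statements. The first is needed in Section~\ref{sect:applications}.)

\begin{defi}
For $x\in U(F)$ put $V_x=\bigcap_{\fp\notin\Sigma}V_{x,\fp}$. For $\eta\in V$ put
$$
A_\eta=\{x\in U(F)\mid \eta\in V_x,\ \text{and}\ x\in\Omega_v\ \text{for all}\ v\in\Sigma\}.
$$
\end{defi}

\begin{lemm}
\label{lemm:split}
If $x\in A_\eta$, then $\alpha_\eta(x)=0$ in $\Br(F)$. Moreover $\sigma(A_\eta)=A_{\sigma\eta}$ for all $\sigma\in G$.
\end{lemm}

\begin{proof}
The invariants of $\alpha_\eta(x)$ at $v\in\Sigma$ vanish by the choice of $\Omega_v$. Let $\fp\notin\Sigma$. If $x$ does not meet $f$ at $\fp$, then $x\in\cU(\cO_\fp)$, and the invariant vanishes because $\Br(\cO_\fp)=0$. If $x$ meets $f$ at $\fp$, the invariant vanishes by (B3) in the smooth case and by definition in the singular case. Hence $\alpha_\eta(x)=0$ by (B2).

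Since $f$ is defined over $F_0$ and $\sigma(\alpha_\eta)=\alpha_{\sigma\eta}$, we have $V_{\sigma x,\sigma\fp}=\sigma(V_{x,\fp})$. Thus $V_{\sigma x}=\sigma(V_x)$. The conditions at $\Sigma$ are permuted by $G$, so the second assertion follows.
\end{proof}

\subsection{The criterion}

\begin{theo}
\label{theo:criterion}
With the notation above, the following hold.
\begin{enumerate}
\item There is a subspace $W\subset V$ of codimension at most $k$ such that $\bigcap_{\eta\in W}A_\eta$ is not thin in $\bP^2(F)$.
\item Suppose that the Galois orbit of $\eta\in V$ meets every subspace of $V$ of codimension at most $k$. Then
$$
\#\{x\in A_\eta\mid H(x)\le B\}\gg\frac{B}{(\log B)^\kappa},\qquad B\ra\infty .
$$
In particular, $A_\eta$ is not thin.
\end{enumerate}
\end{theo}

\begin{proof}
Let $P$ be the set given by Proposition~\ref{prop:sieve} for our $\Sigma$ and $\Omega_v$. For $x\in P$, at most $k$ of the subspaces $V_{x,\fp}$ are proper, so
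\begin{equation}
\label{eqn:codim}
\operatorname{codim} V_x\le k .
\end{equation}

(1) The set $P$ is not thin, by (T1). It is the union of the finitely many sets $\{x\in P\mid V_x=W\}$, so one of these is not thin. That set is contained in $A_\eta$ for every $\eta\in W$.

(2) Let $x\in P$. By \eqref{eqn:codim} and the hypothesis, there is a $\sigma\in G$ with $\sigma\eta\in V_x$. Then $x\in A_{\sigma\eta}=\sigma(A_\eta)$. Hence
$$
P\subset\bigcup_{\sigma\in G}\sigma(A_\eta).
$$
The height $H$ is invariant under $G$, so
$$
\#\{x\in A_\eta\mid H(x)\le B\}\ \ge\ \frac{1}{\#G}\,\#\{x\in P\mid H(x)\le B\}.
$$
We conclude by Proposition~\ref{prop:sieve} and (T1).
\end{proof}

\begin{coro}
\label{coro:hilbert}
Let $\pi:X\dashrightarrow\bP^2$ be a dominant rational map of $F$-varieties. Suppose that on a dense open subset of $X$ it is a Severi--Brauer scheme of class $\alpha_\eta$ over a dense open subset $U'\subset U$. Let $A\subset U(F)$ be a set of points at which $\alpha_\eta$ vanishes. Then $A\cap U'(F)\subset\pi(X(F))$. If $A$ is not thin, then $X(F)$ is not thin.
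\end{coro}

\begin{proof}
For $x\in A\cap U'(F)$, the fiber $X_x$ is a Severi--Brauer variety with trivial class, hence a projective space over $F$. Let $Z\subset X(F)$ be thin. If $A$ is not thin, Lemma~\ref{lemm:fibration} provides an $x\in A\cap U'(F)$ such that $Z\cap X_x(F)$ is thin in $X_x$. Then $X_x(F)\not\subset Z$.
\end{proof}

\begin{rema}
\label{rema:model}
Suppose that $\pi$ is given over $\Qbar$ and that its generic fiber is a Severi--Brauer variety of class $\eta$. Choose a model over a number field. By (B1), over every sufficiently large $F$ the class of the generic fiber equals $\alpha_\eta$. Spreading out, we see that the hypothesis of Corollary~\ref{coro:hilbert} holds over such $F$.
\end{rema}

\section{Conic bundles over rational surfaces}
\label{sect:conic}

The hypothesis of Theorem~\ref{theo:criterion}(2) is a matter of linear algebra.

\begin{lemm}
\label{lemm:orbits}
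Let $V$ be a symplectic $\bF_\ell$-vector space of dimension $2g\ge4$. Suppose that either
\begin{itemize}
\item $\Gamma=\Sp(V)$ and $k<2g$, or
\item $\ell=2$, $\Gamma=\mathrm O(q)$ for a quadratic refinement $q$, and $k<g$.
\end{itemize}
Then the $\Gamma$-orbit of any nonzero vector meets every subspace $W\subset V$ of codimension at most $k$.
\end{lemm}

\begin{proof}
In the first case $W\ne0$, and $\Gamma$ is transitive on nonzero vectors. In the second case, Witt's theorem shows that two nonzero vectors lie in the same orbit if $q$ takes the same value on them. We have $\dim W\ge g+1\ge3$. By the Chevalley--Warning theorem, $q$ has a nontrivial zero in $W$. On the other hand $q$ does not vanish identically on $W$, since $W$ would then be isotropic of dimension greater than $g$. So $q$ takes both values on $W\setminus\{0\}$.
\end{proof}

\subsection{The plane}

Let $\Delta=\{f=0\}$ be a smooth plane curve of degree $d$ over $F_0$. We apply Section~\ref{sect:galois} with $\ell=2$ and $V=\Br(U_\Qbar)[2]$, which we identify with $H^1(\Delta_\Qbar,\bZ/2)$ by \eqref{eqn:residue}. Here $\kappa=1$, so
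$$
k=2d,\qquad \dim V=2g=(d-1)(d-2).
$$

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Delta$ outside the thin set of Proposition~\ref{prop:monodromy}, and let $\eta\ne0$ be the class of $X$. If $d\ge6$ is even, the Galois image contains $\Sp(V)$, and $2d<(d-1)(d-2)=2g$. If $d\ge7$ is odd, the Galois image contains $\mathrm O(q)$, and $2d<(d-1)(d-2)/2=g$; for $d=7$ this reads $14<15$. By Lemma~\ref{lemm:orbits}, the Galois orbit of $\eta$ meets every subspace of codimension at most $k$.

Let $F/F_0$ be a finite Galois extension that is large enough for Lemma~\ref{lemm:lift} and Remark~\ref{rema:model}. Theorem~\ref{theo:criterion}(2) gives
\begin{equation}
\label{eqn:Aeta}
\#\{x\in A_\eta\mid H(x)\le B\}\gg B/\log B .
\end{equation}
By (T1), this bound is unaffected if we remove a proper closed subset of $\bP^2$. Both assertions now follow from Lemma~\ref{lemm:split} and Corollary~\ref{coro:hilbert}.
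\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Let $F_0$ be a field of definition of $\Delta$. Theorem~\ref{theo:criterion}(1) gives a number field $F$ and a subspace $W$ of dimension at least
$$
(d-1)(d-2)-2d=d^2-5d+2,
$$
such that all $\alpha_\eta$ with $\eta\in W$ vanish on a subset of $U(F)$ that is not thin. By (T2) this subset is not thin over any finite extension of $F$. Apply Remark~\ref{rema:model} and Corollary~\ref{coro:hilbert}.
\end{proof}

\subsection{Other rational surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Choose a dense open subset $S^\circ\subset S$ and an isomorphism $S^\circ\cong\bP^2\setminus\{f_0=0\}$ over $F_0$, where $f_0$ is a squarefree form. Let $c$ be the $A$-degree of the strict transform in $S$ of a general line. Take $m$ large, and let $\Delta\in|mA|(F_0)$ lie outside the thin set of Proposition~\ref{prop:monodromy}. Then $\Delta$ is geometrically irreducible, and we may assume that it meets $S^\circ$.

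The closure of $\Delta\cap S^\circ$ in $\bP^2$ is a geometrically irreducible curve $\{f_1=0\}$. It has degree at most $cm$, as one sees by intersecting with a general line. Put $f=f_0f_1$, scaled to have integral coefficients, so that $U=S^\circ\setminus\Delta$. We may take $\kappa=1+\deg f_0$, which is independent of $m$. Therefore
$$
k\le\beta_\kappa(cm+\deg f_0).
$$
By (B1), the group \eqref{eqn:residue} embeds in $\Br(U_\Qbar)[\ell]$ as a Galois-stable subgroup $V$. Its dimension is
$$
2g=m^2A^2+mA\cdot K_S+2 .
$$
So $k<g$ once $m$ is large in terms of $S$ and $A$. By Proposition~\ref{prop:monodromy} and Lemma~\ref{lemm:orbits}, every nonzero $\eta\in V$ satisfies the hypothesis of Theorem~\ref{theo:criterion}(2). Hence $A_\eta$ is not thin, and we conclude by Lemma~\ref{lemm:split}, Remark~\ref{rema:model} and Corollary~\ref{coro:hilbert}.
\end{proof}

\section{Arithmetic applications}
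\label{sect:applications}

We now prove Theorem~\ref{thm:manin}. Keep the notation of the proof of Theorem~\ref{thm:main}, and fix a thin set $Z\subset X(F)$. The morphism $\pi$ is smooth over $U$, and $X_x\cong\bP^1_F$ for $x\in A_\eta$. Let $A'$ be the set of $x\in A_\eta$ such that $Z\cap X_x(F)$ is thin in $X_x$. By Lemma~\ref{lemm:fibration}, (T1) and \eqref{eqn:Aeta},
\begin{equation}
\label{eqn:Aprime}
\#\{x\in A'\mid H(x)\le B\}\gg B/\log B .
\end{equation}
For $x\in A'$ the set $Z$ has density zero in $X_x(F)$, again by (T1).

\subsection{Discriminants of large degree}

\begin{proof}[Proof of Theorem~\ref{thm:manin}(1)]
Let $h$ be the pullback of a line, so that $h^2$ is the class of a fiber and $K_X\cdot h^2=-2$. A general surface $Y\in|h|$ is a conic bundle over $\bP^1$ with $d$ singular fibers. Hence
$$
8-d=K_Y^2=(K_X+h)^2\cdot h=K_X^2\cdot h-4 .
$$
Since $X$ has Picard rank two, we can write $L\equiv-\mu K_X+\nu h$, where $2\mu=L\cdot h^2>0$. Ampleness gives
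$$
0<L^2\cdot h=\mu^2(12-d)+4\mu\nu,
$$
so $\nu>0$ when $d\ge12$. The class $K_X+\mu^{-1}L\equiv(\nu/\mu)h$ is thus nonzero and pseudo-effective, but not big. It follows that
$$
a(X,L)=1/\mu,\qquad b(X,L)=1 .
$$
Choose $x\in A'$. The divisor $L$ has degree $2\mu$ on $X_x\cong\bP^1_F$. So this fiber contains $\gg B^{1/\mu}$ points outside $Z$ of height at most $B$.
\end{proof}

In the language of \cite{LTT}, the adjoint divisor is never rigid here, and no ample divisor on $X$ is balanced. The expected growth comes from individual fibers. The content of the statement is that, over one fixed number field, no thin set absorbs all the soluble ones.

\subsection{Balanced Fano threefolds of degree twelve}

Let $X\subset\bP^2\times\bP^2$ be a smooth divisor of bidegree $(2,2)$ whose first projection is a standard conic bundle with smooth discriminant. This discriminant is the sextic defined by the determinant of a symmetric $3\times3$ matrix of quadratic forms. A general plane sextic has such an equation \cite[\S4]{Bea00}. The threefolds to which Theorem~\ref{thm:manin}(2) applies are therefore Zariski dense in their family.

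\begin{proof}[Proof of Theorem~\ref{thm:manin}(2)]
We are free to enlarge the set $\Sigma$ of Section~\ref{sect:galois}. We may thus assume that $\pi$ extends to a conic bundle over $\bP^2_{\cO_\Sigma}$ that is smooth over $\cU$, that its other fibers are pairs of distinct lines, and that these lines form the double cover $\partial\alpha_\eta$.

Give $\omega_{X/\bP^2}^{-1}$ an adelic metric that comes from this model outside $\Sigma$, and let $H_{\mathrm{rel}}$ be the associated height. Any two anticanonical heights on $X$ have bounded ratio, so we may use $H_{\mathrm{rel}}(y)H(\pi(y))$.

Let $x\in A'$. The restriction of $H_{\mathrm{rel}}$ to $X_x\cong\bP^1_F$ is an anticanonical height. By Peyre's form of Schanuel's theorem \cite[\S6]{Pey}, the number of $y\in X_x(F)$ with $H_{\mathrm{rel}}(y)\le T$ is asymptotic to $c\,\tau(x)T$. Here $c>0$ depends only on $F$, and
$$
\tau(x)=\prod_{v\mid\infty}\tau_v(x)\prod_{\fp}\Big(1-\frac1{\Nm\fp}\Big)\tau_\fp(x),
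$$
where $\tau_v(x)$ is the volume of $X_x(F_v)$ for the measure defined by the metric.

We claim that $\tau(x)\gg1$ uniformly for $x\in A'$. For $v\in\Sigma$, the fibers over the compact closure of $\Omega_v$ are smooth and have $F_v$-points. So $\tau_v$ is continuous and positive there, and hence bounded below. For $\fp\notin\Sigma$, each smooth $\bF_\fp$-point of the reduction of $X_x$ contributes $1/\Nm\fp$ to $\tau_\fp(x)$. If the reduction is smooth, there are $\Nm\fp+1$ such points. If it is singular, then both of its lines are defined over $\bF_\fp$, because $\eta\in V_{x,\fp}$, and there are $2\Nm\fp$ such points. In either case the factor at $\fp$ is at least $1-\Nm\fp^{-2}$. This proves the claim.

Summing over any finite set of fibers, and recalling that $Z$ has density zero in each, we obtain
$$
\liminf_{B\ra\infty}\frac{N(X(F)\setminus Z,-K_X,B)}{B}\ \ge\ c\sum_{x\in A'}\frac{\tau(x)}{H(x)}\ \gg\ \sum_{x\in A'}\frac1{H(x)} .
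$$
By \eqref{eqn:Aprime} and partial summation, the last series diverges together with $\int^\infty dt/(t\log t)$.
\end{proof}

\end{document}
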